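# The exact spectral gap of one-dimensional random quantum circuits, for all moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the spectral gap of the Haar-random brickwork circuit on $n$ qudits of dimension $q$ tends to $1-(2q/(q^2+1))^2$, for every $q\ge2$ and every moment $t\ge2$. In fact, for all but finitely many pairs $(n,q)$, the gap equals $1-\big(\tfrac{2q}{q^2+1}\cos\tfrac\pi n\big)^2$ for all $t\ge2$ simultaneously. The proof combines the sharp martingale inequality of Spitzer and Starr with new bounds on the angle between overlapping Haar projections, valid in every representation.

## 1. The problem and the results

Let $n\ge3$, and let $V$ be a finite-dimensional unitary representation of $U(q^n)$. For a subsystem $X$, let $P_X$ project onto the vectors fixed by $U(X)\otimes1$. Put $P_j=P_{\{j,j+1\}}$ for $1\le j<n$. Let $P_{\rm o}$ and $P_{\rm e}$ be the products of the $P_j$ over odd and even $j$. Define
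$$\lambda(V)=\|P_{\rm e}P_{\rm o}-P_{\{1,\dots,n\}}\|,\qquad \lambda(n,q)=\sup_V\lambda(V).$$
If $V_t$ is the representation $U^{\otimes t}\otimes\bar U^{\otimes t}$, the $t$-th moment gap of the open brickwork circuit is $1-\lambda(V_t)^2$. Throughout,
$$p=\frac1{q^2+1},\qquad \rho=\frac{2q}{q^2+1}=2\sqrt{p(1-p)}.$$

It has been conjectured that $\lambda(V_t)\to\rho$ as $n\to\infty$, for every $t\ge2$. See Hunter-Jones [7] and the formulation in [1].

**Previous results.**

- For $t=2$, $\lambda(V_2)=\rho\cos(\pi/n)$ (Žnidarič [10]; Deneris et al. [5]).
- Brandão, Harrow and Horodecki [3] proved a gap of inverse-polynomial size in $t$, using Nachtergaele's martingale method [8]. Chen et al. [4] improved this to inverse-polylogarithmic, for qubits and $t\le O(2^{2n/5})$.
- For $t\le q$, Allen, Belkin and Clark [1] proved $\lambda(V_t)\le\rho\,(1+\sqrt{1+q^{-2}})/2$.
- Baer and Haah [2] proved the first gap uniform in $n$ and $t$, namely $\lambda(n,2)<1-2^{-53}$.
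- Dong and Fan [6] improved this to $\lambda(n,2)<39/40$ and showed $1/2\le\lambda(3,2)\le20/21$. They found the exact gap for Clifford gates and left the Haar case open.

**Theorem 1.**

(a) *There is an $n_0$ such that, if $q\ge5$ or $n\ge n_0$, then*
$$\lambda(n,q)=\lambda(V_t)=\frac{2q}{q^2+1}\cos\frac\pi n\qquad\text{for every }t\ge2 .$$

(b) *For every $n$, we have $\lambda(n,q)\le\rho$ if $q\ge3$, and $\lambda(n,2)\le7/8$. Also $\lambda(3,2)\le6/\sqrt{85}<0.66$.*

Part (a) proves the conjecture for every $q$. Some exception is necessary, since $\lambda(3,2)\ge1/2>2/5$. We do not compute $n_0$.

We also obtain an overlap theorem. Unlike the estimates in [3, 4], it does not depend on $t$.

**Theorem 2.** *For systems $A,B,C$ of any dimensions, and in every representation of $U(ABC)$,*
$$\|P_{AB}P_{BC}-P_{ABC}\|\le 2/\dim B .$$

The key idea comes from Spitzer and Starr [9]. They sharpened the martingale method so that it gives the exact gap of the XXZ chain. Section 2 shows that their inequality applies to brickwork layers with no loss. The remaining work is to control the angles it requires in all representations.

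**Conventions.** We write $a,b,c,d$ for the dimensions of $A,B,C,D$. Gates include global phases, so all $P_X$ vanish in an irreducible representation (irrep) on which scalars act nontrivially. Among the other irreps, call one *high* if the positive entries of its highest weight sum to at least 3. The rest occur in $V_2$.

Put
$$\varepsilon(V)=\|P_{AB}P_{BC}-P_{ABC}\|^2 .$$
This is the top eigenvalue of $P_{BC}P_{AB}P_{BC}$ on the complement of the invariant vectors. An eigenvector with nonzero eigenvalue is fixed by $U(A)\times U(BC)$.

## 2. The Spitzer–Starr inequality for brickwork circuits

Assume $V$ has no invariant vector, and let $H=2-P_{\rm o}-P_{\rm e}$. Two projections, not both zero, satisfy $\|P+P'\|=1+\|PP'\|$. So for $\lambda\ge0$, we have $\lambda(V)\le\lambda$ if and only if $H\ge1-\lambda$.

Let $G_0=G_1=1$ and $G_k=P_{\{1,\dots,k\}}$ for $k\ge2$. The projections $E_k=G_k-G_{k+1}$, $0\le k<n$, are mutually orthogonal and sum to 1. Since $P_j$ commutes with $G_k$ for $k\ne j$, the operator
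$$R_j=(1-P_j)G_{j-1}$$
is a projection, and $R_j\le E_{j-1}+E_j$. The $R_j$ of a given parity are therefore mutually orthogonal. They are also annihilated by the layer of that parity. Hence
$$H\ge\sum_jR_j.\tag{1}$$

Let $\varepsilon_1=0$. For $j\ge2$, let $\varepsilon_j<1$ be any upper bound for $\varepsilon(V)$ with $A=\{1,\dots,j-1\}$, $B=\{j\}$, $C=\{j+1\}$. Put $\sigma_j=\sqrt{\varepsilon_j}$ and $\kappa_j=\sqrt{1-\varepsilon_j}$.

**Lemma 3.** *For $\psi\in V$ let $x_j=\|E_j\psi\|$, $y_j=\|R_j\psi\|$ and $\zeta_j=\|E_jP_jE_{j-1}\psi\|$. Then*
$$y_j\ge\kappa_jx_j-\sigma_jx_{j-1},\qquad y_j\ge\kappa_jx_j-\zeta_j/\kappa_j.\tag{2}$$
*Moreover $\lambda(V)\le\|J\|$, where $J$ is the symmetric tridiagonal matrix of size $n-1$ with zero diagonal and $J_{j,j-1}=\sigma_j\kappa_{j-1}$.*

*Proof.* The first step is that of [9]. Assume $x_j>0$, and let $u=E_j\psi/x_j$ and $\eta=\|P_ju\|^2\le\varepsilon_j$. Then $R_ju=(1-P_j)u$ has norm $\sqrt{1-\eta}$. Its component orthogonal to $u$ has norm $\sqrt{\eta(1-\eta)}$. By Cauchy–Schwarz,
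$$\sqrt{1-\eta}\;y_j\ge|\langle R_ju,\psi\rangle|\ge(1-\eta)x_j-|\langle R_ju,E_{j-1}\psi\rangle| .$$
The last inner product is at most $\sqrt{\eta(1-\eta)}\,x_{j-1}$, and also at most $\zeta_j$. This gives (2).

Write the first inequality of (2) as $y\ge\Gamma x$, with $\Gamma$ bidiagonal. The matrix $\Gamma^{-1}$ has nonnegative entries, so $\|x\|\le\|\Gamma^{-1}\|\,\|y\|$. Since $\Gamma\Gamma^T=1-J$, we get $\|y\|^2\ge(1-\|J\|)\|x\|^2$. Now use (1). ∎

By the arithmetic–geometric mean inequality, $\|J\|\le\lambda$ whenever some numbers $g_j\in[0,1]$ satisfy
$$\varepsilon_j(1-\varepsilon_{j-1})\le\lambda^2g_j(1-g_{j-1})\qquad(j\ge2).\tag{3}$$

**The second moment.** We recover the known value in this framework. In $V_2$, the invariants of a subsystem are spanned by the identity $I$ and the swap $F$. Taking traces against $I$ and $F$ gives
$$P_{AB}(I_AF_B)=\frac{b(a^2-1)\,I_AI_B+a(b^2-1)\,F_AF_B}{a^2b^2-1}.$$
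Modulo invariants, the vectors fixed by $U(A)\times U(BC)$ are spanned by $I_AF_BF_C$ and $F_AI_BI_C$. Applying the formula twice, with $b=c=q$, gives
$$\varepsilon(V_2)=\varepsilon^\circ(a):=p\,\frac{q^2(a^2-1)}{a^2q^2-1}.$$
Since $\varepsilon^\circ(qa)(1-\varepsilon^\circ(a))=\rho^2/4$,
$$\varepsilon_j=\varepsilon^\circ(q^{j-1})\text{ for all }j\quad\Longrightarrow\quad\|J\|=\rho\cos(\pi/n).\tag{4}$$

Conversely, let $v_k=I^{\otimes k}\otimes F^{\otimes(n-k)}$. Then $P_jv_k=v_k$ for $j\ne k$, and $P_kv_k=\frac\rho2(v_{k-1}+v_{k+1})$. Modulo invariants, $\sum_k\sin(\pi k/n)v_k$ is therefore an eigenvector of $H$ with eigenvalue $1-\rho\cos(\pi/n)$. As $V_2\subset V_t$,
$$\lambda(V_t)\ge\lambda(V_2)=\rho\cos(\pi/n)\qquad(t\ge2).\tag{5}$$

## 3. Three tools

**Averaging.** By Schur's lemma, the average of the conjugates of a projection in an irrep $X$ is the scalar $\operatorname{rank}/\dim X$.

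**Lemma 4 (harmonic mean).** *Suppose $0\le K\le L$, with $L$ invertible. If $Kf=\mu f$ with $\|f\|=1$ and $\mu>0$, then $1/\mu\ge\langle f,L^{-1}f\rangle$.*

*Proof.* Evaluate $\mu|f\rangle\langle f|\le L$ on the vector $L^{-1}f$. ∎

For a representation of $U(N)$, let $m_\omega$ be the multiplicity of the weight $\omega$. Let $w_0,w_1,w_2$ be the total multiplicities of the zero weight, of the roots, and of all other weights. Put
$$\alpha_N=\frac{N(N-2)}{4(N+1)}.$$

**Lemma 5.** *Let $X$ be a nontrivial irrep of $U(N)$.*

(a) *$w_1\ge Nw_0$.*

(b) *If $N\ge4$ and $X$ is not the adjoint, then $w_2\ge\frac{N-2}4w_1\ge\alpha_N(w_0+w_1)$.*

(c) *If $N\ge4$, the weights $k(e_i-e_j)$ with $i\ne j$ and $k\ge2$ occupy a fraction at most $2/N$ of $X$. Those with $k=2$ occupy at most $4/(N^2-N+6)$.*

*Proof.* If $\omega$ is not the highest weight, the simple raising operators have no common kernel on its weight space. Hence $m_\omega\le\sum_im_{\omega+e_i-e_{i+1}}$.

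Taking $\omega=0$ gives (a), since the $N(N-1)$ roots have equal multiplicities.

Taking $\omega=e_1-e_N$, and omitting zero entries, gives
$$m_{(1,-1)}\le m_{(2,-1,-1)}+m_{(1,1,-2)}+(N-3)m_{(1,1,-1,-1)}.$$
The three permutation orbits on the right have sizes $N(N-1)(N-2)$ times $\frac12$, $\frac12$ and $\frac{N-3}4$. This gives (b).

For (c), use the standard fact that multiplicities of dominant weights do not decrease as one goes down in the dominance order. For the first claim, compare $(k,-k)$ with $(k,-1,1-k)$, whose orbit is at least $(N-2)/2$ times larger. For the second, compare $(2,-2)$ with the four weights in the display. ∎

## 4. Vectors fixed by $U(B)$ in representations of $U(BC)$

For an irrep $W$ of $U(BC)$, put $r(W)=\dim W^{U(B)}/\dim W$. It vanishes unless scalars act trivially, which we assume in this section.

**Lemma 6.** *If $b\ge3$, $c\ge2$ and $W$ is nontrivial, then*
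$$r(W)\le\theta:=\frac{c}{1+(c-1)b^2}.$$

*Proof.* Restrict $W$ to the block-diagonal subgroup $SU(b)^c$. Sort the constituents $X_1\otimes\dots\otimes X_c$ into three classes:

- Class 0: all factors are trivial.
- Class 1: one factor is $B$, one is $B^*$, and the others are trivial.
- Class 2: everything else.

Let $\phi$ be the fraction of a constituent fixed by the diagonal $SU(b)$. For irreducible $Y$, the invariants of $Y\otimes Z$ have dimension at most $\dim Z/\dim Y$. So $\phi\le(\dim X_i)^{-2}$ for each $i$. In classes 0 and 1, $\phi$ equals $1$ and $b^{-2}$.

In class 2 there are three possibilities.

- Some factor is not $1$, $B$ or $B^*$. It then has dimension at least $\max(6,\binom b2)$.
- Only one factor is nontrivial. Then $\phi=0$.
- Two factors both equal $B$, or both equal $B^*$. Splitting their product into symmetric and exterior squares gives $\phi\le b^{-2}\binom b2^{-1}$.

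Thus in class 2
$$\phi\le\tfrac1{27}\quad(b=3),\qquad \phi\le\tbinom b2^{-2}\quad(b\ge4).\tag{6}$$

Let $s_0,s_1$ be the total dimensions of classes 0 and 1. Each of the $c(c-1)$ types in class 1 has the same multiplicity $m$, so $s_1=c(c-1)b^2m$.

Each off-diagonal block $\mathfrak g_{ij}$ of $\mathfrak{gl}(bc)$ is a class 1 module. A class 0 vector $v$ defines an intertwiner $\mathfrak g_{ij}\to W$ by $Z\mapsto Zv$. The blocks $\mathfrak g_{12},\mathfrak g_{23},\dots,\mathfrak g_{c1}$ generate $\mathfrak{sl}(bc)$, so these $c$ intertwiners all vanish only if $v=0$. Hence $s_0\le cm$, that is, $s_1\ge(c-1)b^2s_0$. Therefore
$$s_0+s_1/b^2\le\theta\,(s_0+s_1).\tag{7}$$
The bounds in (6) are less than $\theta$, and the lemma follows. ∎

For irreps $W_1,\dots,W_k$, let $\Pi_i(u)$ project $W_i$ onto the vectors fixed by $uU(B)u^{-1}$. Define
$$M(W_1,\dots,W_k)=\int_{U(BC)}\Pi_1(u)\otimes\dots\otimes\Pi_k(u)\,du .$$
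Replacing a factor by the identity can only increase this operator. In particular $M\le r(W_i)$ for each $i$.

Let $S$ be the 20-dimensional irrep of $U(4)$ with highest weight $(1,1,-1,-1)$.

**Proposition 7.** *Let $b=c=q$. There is $p'<p$, depending only on $q$, with the following properties. For $q\ge5$ one may take $p'=5p/9$.*

(a) *$r(\mathrm{adj})=p$, and $r(S)=3/10$ when $q=2$. Every other nontrivial irrep has $r(W)\le p'$.*

(b) *$M(W_1,W_2,W_3)\le p'$ for any three nontrivial irreps.*

*Proof of (a).* Clearly $r(\mathrm{adj})=(q^2-1)/(q^4-1)=p$.

**The case $q\ge3$.** Let $W$ be nontrivial and not the adjoint. We bound $\nu=(s_0+s_1)/\dim W$.

Call a weight *special* if it equals $\beta+\delta$, where $\beta$ is an integer vector constant on each block, and $\delta$ is zero or a root joining different blocks. Every weight occurring in class 0 or 1 is special. A fraction $q/(q+1)$ of the roots is special.

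Let $\omega=\beta+\delta$ be special and neither zero nor a root. Then $\beta\ne0$ has sum zero, so its maximum $\beta_+$ and minimum $\beta_-$ differ by at least 2. Choose one block attaining each. Swap an entry of the first with an entry of the second, avoiding the support of $\delta$. This gives at least $(q-1)^2$ weights $\omega'$ with the same multiplicity as $\omega$.

In $\omega'$, exactly two blocks contain entries differing by at least 2, so $\omega'$ is not special. Given which of the two was the $\beta_+$ block, the swapped entries are its unique minimum and the other block's unique maximum. So each $\omega'$ arises at most twice. Consequently
$$\nu\le\frac{w_0+\frac q{q+1}w_1+\frac2{2+(q-1)^2}w_2}{w_0+w_1+w_2}.$$
Now apply Lemma 5 with $N=q^2$, together with (6) and (7).

- For $q=3$, the cone $w_0\ge0$, $w_1\ge9w_0$, $w_2\ge\frac74w_1$ has extreme rays $(4,36,63)$, $(0,4,7)$ and $(0,0,1)$. Hence $\nu\le\frac{52}{103}$, and $r\le\frac{52}{103}\cdot\frac3{19}+\frac{51}{103}\cdot\frac1{27}<0.099<p$.
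- For $q=4$, $\alpha_{16}>3$ gives $\nu\le\frac12$. Hence $r\le\frac12(\frac4{49}+\frac1{36})<0.055<p$.
- For $q\ge5$, $\alpha_{q^2}>5.5$ gives $\nu\le\frac{1+5.5/9}{6.5}<\frac14$. Hence $r\le\frac14\cdot\frac5{4q^2}+\frac34\cdot\frac1{4q^2}=\frac1{2q^2}<\frac{5p}9$.

**The case $q=2$.** Under $SU(4)\to SO(6)$, the group $SU(B)$ maps onto the $SO(3)$ acting on coordinates $4,5,6$. The irrep $W$ has an $SO(6)$ highest weight $\mu_1\ge\mu_2\ge|\mu_3|$, with integer entries and even sum. Put $l=(\mu_1+2,\mu_2+1,|\mu_3|)$.

The interlacing branching rules give $\dim W^{SO(3)}=\frac12\prod_{i<j}(l_i-l_j)$. Weyl's formula gives $\dim W=\frac1{12}\prod_{i<j}(l_i^2-l_j^2)$. Hence
$$r(W)=\frac6{(l_1+l_2)(l_1+l_3)(l_2+l_3)}.$$
This is $1/5$ for $\mathrm{adj}=(1,1,0)$ and $3/10$ for $S=(2,0,0)$. It is at most $1/7$ for every other nontrivial $W$.

*Proof of (b).* By (a), we may assume that each $W_i$ is $\mathrm{adj}$ or, if $q=2$, $S$.

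**Two factors.** On the $Y$-isotypic part of $W_1\otimes W_2$ we have $M(W_1,W_2)\le r(Y)$, because the range of $\Pi_1(1)\otimes\Pi_2(1)$ is fixed by $U(B)$.

Suppose $M$ is a scalar on a copy of $Y$ given by an invariant trilinear form $T$. Taking the trace shows that this scalar is the fraction of $\|T\|^2$ carried by the $U(B)$-fixed subspaces. By invariance, restricting two arguments to these subspaces gives the same norm as restricting all three.

The two adjoints in $\mathrm{adj}\otimes\mathrm{adj}$ are the antisymmetric one, $\operatorname{tr}X[Y,Z]$, and the symmetric one, $\operatorname{tr}X\{Y,Z\}$. On $\mathfrak{su}(m)$ their squared norms are $2m(m^2-1)$ and $2(m^2-4)(m^2-1)/m$. The isometric embedding $X\mapsto q^{-1/2}1\otimes X$ divides these by $q$. So both scalars are at most $p/q^2$.

For $q\ge3$, put $N=q^2$. The remaining nontrivial constituents of $\mathrm{adj}\otimes\mathrm{adj}$ have dimension at least $N^2(N+1)(N-3)/4$, while $\operatorname{tr}M=(N-1)^2$. Thus, off the invariant line,
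$$M(\mathrm{adj},\mathrm{adj})\le e:=\frac{4p}{q^2-3}.$$

For $q=2$, realize $\mathrm{adj}$ and $S$ as the antisymmetric and the traceless symmetric $6\times6$ matrices. The fixed subspaces are $\mathfrak{so}(3)$ and $\mathrm{Sym}^2_0(\mathbb C^3)\oplus\mathbb Ch$, where $h=\operatorname{diag}(1,1,1,-1,-1,-1)/\sqrt6$. Three further forms are needed, each unique up to scale.

- $(\mathrm{adj},\mathrm{adj},S)$. The form is $\operatorname{tr}XYZ$. With $X,Y\in\mathfrak{so}(m)$ and $Z\in S$, its squared norm is $\binom m2(\frac13+\frac{m-2}4)$. The ratio of the values at $m=3$ and $m=6$ is $7/80$.
- $(\mathrm{adj},S,S)$. The form is the Lie algebra action. Its squared norms are proportional to Casimir traces, so the ratio is $\frac{5\cdot6}{20\cdot12}=\frac18$.
- $(S,S,S)$. The form is $\operatorname{tr}XYZ$. On $\mathrm{Sym}_0^2(\mathbb C^m)$ its squared norm is $(m-1)(m^2-4)(m+4)/(8m)$. The terms involving $h$ add $3\cdot\frac56$. The ratio is $(\frac{35}{12}+\frac52)/\frac{100}3=\frac{13}{80}$.

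All other nontrivial constituents have $r(Y)\le1/7$. So for $q=2$, $M(W_1,W_2)\le e:=13/80$ off the invariant vectors. For every $q$ we have $e<p$.

**Three factors.** If two of the $W_i$ differ, their product has no invariant vector, and $M\le e$.

Otherwise all three equal one real irrep $W$. Let $s_{ij}$ project onto the invariant line in factors $i,j$. The product of two different $s_{ij}$ has norm $1/\dim W$, so $\|s_{12}+s_{13}+s_{23}\|\le1+2/\dim W$. A top unit eigenvector of $M(W,W,W)$ therefore has $\langle s_{ij}\rangle\le s:=\frac13(1+2/\dim W)$ for some pair.

Apply Lemma 4 with $L=r(W)s_{ij}+e(1-s_{ij})$:
$$\|M(W,W,W)\|^{-1}\ge\frac s{r(W)}+\frac{1-s}e .$$
For $W=\mathrm{adj}$ we have $s<2/5$. The right side then exceeds $1/p$, and it exceeds $9/(5p)$ if $q\ge5$. For $W=S$ it equals $\frac{11}9+\frac{152}{39}>5=1/p$. ∎

## 5. Rows and columns

Let $V$ be a representation of $U(AD)$. Its weights are $a\times d$ integer matrices. Consider two subgroups of controlled unitaries:

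- the *row group* $U(D)^a=\{\sum_i|i\rangle\langle i|\otimes u_i\}$, whose diagonal is $U(D)$;
- the *column group* $U(A)^d$, whose diagonal is $U(A)$.

Both contain the maximal torus. Decompose $V$ into isotypic components under the row group. These are indexed by *row types* $(W_1,\dots,W_a)$, and their projections commute with $P_D$. If exactly one $W_i$ is nontrivial, $P_D$ vanishes on the component. If exactly two are, it vanishes unless they are dual.

Define projections onto sets of row types:

- $Q_0$: all rows are trivial.
- $Q_1$: all rows are trivial, or two are adjoint and the rest are trivial.
- $Q_2$: at most two rows are nontrivial.
- $Q_S$ (for $d=4$): two rows equal $S$ and the rest are trivial.

Primes denote the same projections for columns.

**Proposition 8.** *Let $f$ be a unit vector fixed by $U(A)\times U(D)$.*

(a) *If $V$ has no invariant vector and $a,d\ge2$, then $\|Q_0f\|^2\le\dfrac{d+1}{d(a+1)}$.*

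(b) *If $V$ is high and $a,d\ge4$, then $1-\|Q_1f\|^2\ge\dfrac{\alpha_a-1/\alpha_d}{1+\alpha_a}$.*

(c) *If $V$ is high and $d\ge4$, then $\|Q_2f\|^2=O(1/a)$, with an absolute constant.*

(d) *If $d=4$ and $a\ge4$, then $\|Q_Sf\|^2\le40/(a^2-a+6)$.*

*Proof.* Let $P=P_AP_D$. The idea is to bound rows in terms of columns, and columns in terms of rows.

(a) Put $x=\|PQ_0P\|$ and $y=\|PQ_0'P\|$. The row group and $U(A)$ generate $U(AD)$, since $[e_{ii}\otimes Y,e_{ij}\otimes1]=e_{ij}\otimes Y$ for $i\neq j$. As $V$ is finite-dimensional, $x<1$. Likewise $y<1$.

Let $T$ project onto the zero weight space. Then $Q_0P_D\le T$, so
$$PQ_0P\le P_ATP_A=P_A\bar TP_A,$$
where $\bar T$ is the average of the $U(A)$-conjugates of $T$.

On a column type with a nontrivial column, $T$ is at most the projection onto weight zero in that column. Averaging and Lemma 5(a) give $\bar T\le1/(1+a)$ there. Hence
$$PQ_0P\le Q_0'+\frac{1-Q_0'}{1+a}.\tag{8}$$
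If $x>0$, a top eigenvector of the left side lies in the range of $P$. Lemma 4 then gives $1/x\ge1+a(1-y)$.

Put $X=1/(1-x)$ and $Y=1/(1-y)$. The last inequality and its mirror image read
$$X\le1+Y/a,\qquad Y\le1+X/d.$$
These also hold when $x$ or $y$ is zero. Since $X$ is finite, substitution gives $1-x\ge(a-1/d)/(1+a)$, which is (a).

(b) Define $x,y$ using $Q_1,Q_1'$. We first show $x<1$.

Suppose a unit vector $g$ satisfies $Pg=Q_1g=g$. For Hermitian $Z$ on $A$, put $\mathcal B(Z)=\sum_Y\|(Z\otimes Y)\cdot g\|^2$. Here $Y$ runs over an orthonormal Hermitian basis on $D$, and the dot is the Lie algebra action. This form is $U(A)$-invariant and vanishes at $Z=1$. So it is a multiple $\beta$ of the squared norm of the traceless part of $Z$.

The Casimir of $V$ is therefore $\beta(a^2-1)$. The expected sum of the row Casimirs is $\sum_i\mathcal B(e_{ii})=\beta(a-1)$. The adjoint of $U(d)$ has Casimir $2d$, so the Casimir of $V$ is at most $4d(a+1)$.

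But the highest weight of $V$ dominates $(1,1,1,0,\dots,0,-1,-1,-1)$. So its Casimir is at least $6ad-12>4d(a+1)$, a contradiction. Thus $x<1$, and likewise $y<1$.

Now let $T$ project onto the weights $0$ and $(e_i-e_j)\otimes(e_k-e_l)$. Weights of a $U(D)$-fixed vector have zero column sums, so $Q_1P_D\le T$. A column type outside $Q_1'$ on which $P_A\ne0$ is of one of two kinds.

- Some column is nontrivial and not adjoint. On the range of $T$ its weight is zero or a root. So $\bar T\le1/(1+\alpha_a)$, by Lemma 5(b).
- Three columns are adjoint. On the range of $T$ one of the three has weight zero. So $\bar T\le3/(a+1)\le1/(1+\alpha_a)$.

Thus (8) holds for $Q_1,Q_1'$, with $\alpha_a$ in place of $a$. Conclude as in (a).

(c) Let $T$ project onto the weights with zero column sums and at most two nonzero rows. Then $Q_2P_D\le T$. Consider the same two kinds of column type.

In the first, the chosen column has weight $k(e_i-e_j)$ with $k\ge0$. In the second, either one of the three columns has weight zero, or two of them have total weight twice a root. Lemma 5 gives $\bar T=O(1/a)$ in both cases. For the last alternative, apply Lemma 5(c) to the constituents of the product of the two columns.

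So $PQ_2P\le Q_1'+O(1/a)(1-Q_1')$. By (b) with rows and columns exchanged, $1-\|PQ_1'P\|\ge1/4$ for all large $a$ and all $d\ge4$. Lemma 4 gives (c).

(d) Let $U(A)$ act on the first two columns only. Let $T$ project onto the vectors whose weight under this action is twice a root. The action on the other two columns commutes with $T$, and the product of the two actions fixes $f$. Averaging and Lemma 5(c) give $\langle f,Tf\rangle\le4/(a^2-a+6)$.

The projection $T$ preserves row types. On a type with two rows $S$, the component of $f$ is maximally entangled in $S\otimes S$. It satisfies the condition defining $T$ exactly when the first of these rows has weight $\pm(1,1,-1,-1)$. This has probability $2/20$. Hence $\langle f,Tf\rangle\ge\|Q_Sf\|^2/10$. ∎

## 6. The angles, and the results for every $n$

Take $D=BC$, and assume $V$ has no invariant vector. The group $U(B)^a$ lies in both $U(AB)$ and the row group, so $P_{AB}$ is at most the projection onto its fixed vectors. Averaging over $U(D)$ gives
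$$P_DP_{AB}P_D\le\bigoplus_{\text{row types}}P_D\,M(W_1,\dots,W_a)\,P_D.\tag{9}$$
Suppose $\varepsilon=\varepsilon(V)>0$, and let $f$ be a top unit eigenvector of the left side. Proposition 8 applies to $f$.

If $r(W)\le r<1$ for all nontrivial $W$, the right side of (9) is at most $Q_0+r(1-Q_0)$. Lemma 4 and Proposition 8(a) give
$$\frac1\varepsilon\ge1+\Big(\frac1r-1\Big)\frac{a-1/d}{a+1}.\tag{10}$$

**Proof of Theorem 2.** The claim is trivial if $b\le2$, $a=1$ or $c=1$. Otherwise Lemma 6 allows $1/r-1\ge(b^2-1)/2$. The last factor in (10) is at least $1/2$. Hence $1/\varepsilon\ge b^2/4$. ∎

Now let $b=c=q$, and set $Q_S=0$ if $q\ge3$. By Proposition 7, inequality (9) implies
$$P_DP_{AB}P_D\le Q_0+p(Q_1-Q_0)+\tfrac3{10}Q_S+p'(1-Q_1-Q_S).\tag{11}$$

**Proof of Theorem 1(a) for $q\ge5$.** Let $a\ge q$, and let $V$ be a high irrep of $U(ABC)$. Proposition 8 gives
$$(1-p)\|Q_0f\|^2\le\frac1{a+1}\le\frac16,\qquad 1-\|Q_1f\|^2\ge\frac{\alpha_5-1/\alpha_{25}}{1+\alpha_5}>0.27 .$$
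Apply Lemma 4 to (11), with $p'=5p/9$:
$$\frac p\varepsilon\ge1-\frac16+\frac45(0.27)>1.04\ge1+\frac1{q^2}\ge\frac p{\varepsilon^\circ(a)}.$$
So $\varepsilon(V)\le\varepsilon^\circ(a)$ for high irreps. The same bound holds for constituents of $V_2$, and therefore in every representation. Lemma 3, (4) and (5) complete the proof. ∎

**Proof of Theorem 1(b).** For $q\ge3$, inequality (10) with $r=p$ gives
$$\varepsilon\le p(1+1/a).\tag{12}$$
Take $\varepsilon_j=p(1+q^{1-j})$ and $g_j=\frac12-3^{-j}$ for $j\ge2$, with $g_1=0$. Then $\varepsilon_2/\rho^2\le10/27<g_2$. For $j\ge3$,
$$4\varepsilon_j(1-\varepsilon_{j-1})/\rho^2\le1+3^{1-j}\le4g_j(1-g_{j-1}).$$
So (3) holds with $\lambda=\rho$.

For $q=2$, inequality (10) with $r=3/10$ gives $\varepsilon\le36/85<3/7$ for $a\ge2$, and $\varepsilon\le4/11$ for $a\ge4$. The first bound gives $\lambda(3,2)\le6/\sqrt{85}$. For $a\ge4$, Lemma 4, (11) and Proposition 8(a),(d) give
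$$\frac1\varepsilon\ge5-\frac5{a+1}-\frac{200}{3(a^2-a+6)}.\tag{13}$$
We may therefore use the following values, with $g_1=0$.

| $j$ | 2 | 3 | 4 | 5 | $\ge6$ |
|---|---|---|---|---|---|
| $\varepsilon_j$ | 3/7 | 4/11 | 3/10 | 0.23 | 0.23 |
| $g_j$ | 0.56 | 0.62 | 0.66 | 0.62 | 0.62 |
| $\frac{64}{49}\varepsilon_j(1-\varepsilon_{j-1})$, rounded up | 0.5598 | 0.2715 | 0.2494 | 0.2103 | 0.2314 |
| $g_j(1-g_{j-1})$ | 0.56 | 0.2728 | 0.2508 | 0.2108 | 0.2356 |

So (3) holds with $\lambda=7/8$. ∎

## 7. Long chains

Fix $q$. Constants in this section depend only on $q$. We show that on long chains, $\lambda(V)$ is bounded away from $\rho$ for all high $V$.

**Lemma 9.** *There is $\mu<\sqrt{p(1-p)}$ such that the following holds for all large $a$. Let $b=c=q$, and let $V$ be a high irrep of $U(ABCZ)$. Let $h$ be a unit vector with $P_Ah=h$ and $P_{AB}h=0$. If $\dim Z>1$, assume also $P_{CZ}h=h$. Then $\|P_{AB}P_{BC}h\|\le\mu$.*

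*Proof.* Let $f=P_{BC}h$ and $s=\|f\|^2$. Since $P_{AB}f=P_{AB}(f-sh)$,
$$\|P_{AB}f\|^2\le s(1-s).\tag{14}$$
Let $Q_2$ refer to the row group $U(BC)^a$. The vector $f$ is fixed by $U(A)\times U(BC)$, and $P_{ABC}f=0$. So (11) and Proposition 8(a),(d) give
$$\|P_{AB}f\|^2\le ps-(p-p')\|(1-Q_2)f\|^2+O(1/a).\tag{15}$$
If $s\le3/4$ this suffices, because $1-p\ge4/5$. Assume $s\ge3/4$.

Let $g=P_{BCZ}f$. The angle bounds of Section 6, applied to the triple $Z,C,B$, give $\|f-g\|^2\le3/7$. (If $\dim Z=1$, then $f=g$.) Hence $\|g\|^2\ge s-\frac37\ge\frac37s$.

Decompose $g$ under the larger row group $U(BCZ)^a$, whose types are preserved by $Q_2$. By Proposition 8(c), the types with at most two nontrivial rows carry squared norm $O(1/a)$.

On any other type, fix three nontrivial rows. On the range of $Q_2$, one of these rows is fixed by $U(BC)$. This is impossible if $\dim Z=1$. Otherwise, average over $U(BCZ)$ and apply Lemma 6 to $U(BC)\subset U(BCZ)$. Each of the three rows contributes at most $2/(1+q^4)\le2/17$. Thus
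$$\|Q_2g\|^2\le\tfrac6{17}\|g\|^2+O(1/a).$$

Now $\|g\|^2=\langle g,f\rangle\le\|Q_2g\|\,\|f\|+\|g\|\,\|(1-Q_2)f\|$. For large $a$ it follows that
$$\|(1-Q_2)f\|\ge\Big(\sqrt{3/7}-\sqrt{6/17}\Big)\sqrt s-O(a^{-1/2})\ge0.05 .$$
By (14) and (15), $\|P_{AB}f\|^2\le\min\{s(1-s),\,ps-\delta\}$ for a constant $\delta>0$. This continuous function of $s\in[3/4,1]$ is everywhere less than $p(1-p)$. ∎

**Lemma 10.** *There are $\delta>0$ and $\ell_0$ with the following property. If $V$ is a high irrep of $U(q^n)$, $\ell\ge\ell_0$ and $G_\ell\psi=\psi$, then*
$$\langle\psi,H\psi\rangle\ge(1-\rho+\delta)\|\psi\|^2 .$$

*Proof.* Let $\|\psi\|=1$. We have $x_j=0$ for $j<\ell$. By (12) and (13), for $j\ge\ell$ we may take a common value $\varepsilon_j=\varepsilon=p+O(q^{-\ell})$.

Put $\sigma=\sqrt\varepsilon$ and $\kappa=\sqrt{1-\varepsilon}$. The constants of [9] are $\gamma=(\kappa-\sigma)^2$ and $\beta=\kappa(\kappa-\sigma)$. As $\ell\to\infty$, $\gamma\to1-\rho$, and $\beta$ stays bounded away from 1.

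Let $G'_m=P_{\{m,\dots,n\}}$ for $m<n$, and $G'_m=1$ otherwise. Define
$$w^2=\sum_k\|(1-G'_{k+2})E_k\psi\|^2 .$$
We prove one bound that is useful for large $w$ and one for small $w$.

*First bound.* By (2), $\kappa x_j\le y_j+\sigma x_{j-1}$ for every vector. Cauchy–Schwarz turns this into
$$R_j\ge\beta E_j-(\beta-\gamma)E_{j-1}\qquad(j\ge\ell).$$
Let $O_m=P_mP_{m+2}\cdots$, with empty products equal to 1. Then $O_{j+2}$ commutes with $R_j$, $E_{j-1}$ and $E_j$. The proof of (1) applies equally to the larger projections
$$\tilde R_j=R_jO_{j+2}+(E_{j-1}+E_j)(1-O_{j+2}).$$
These satisfy
$$\tilde R_j\ge\beta E_j-(\beta-\gamma)E_{j-1}+(1-\beta)(E_{j-1}+E_j)(1-O_{j+2}).$$
Sum over $j\ge\ell$. Theorem 1(b), applied to sites $k+2,\dots,n$, gives $2-O_{k+2}-O_{k+3}\ge\frac18(1-G'_{k+2})$. (This is immediate if there are at most two such sites.) Hence
$$\langle\psi,H\psi\rangle\ge\gamma+\tfrac18(1-\beta)w^2.\tag{16}$$

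*Second bound.* Lemma 9, applied to $G'_{j+1}E_{j-1}\psi$, gives
$$\zeta_j\le\mu x_{j-1}+\|(1-G'_{j+1})E_{j-1}\psi\|.$$
So $\|\zeta\|\le\mu+w$. By (1) and the second inequality in (2),
$$\langle\psi,H\psi\rangle^{1/2}\ge\kappa-(\mu+w)/\kappa.\tag{17}$$

Let $w_*=\frac12\big(\sqrt{p(1-p)}-\mu\big)>0$. If $w\ge w_*$, use (16). If $w\le w_*$, the right side of (17) is at least $\sqrt{1-\rho}+w_*-o(1)$ as $\ell\to\infty$. ∎

**Proof of Theorem 1(a) for large $n$.** Let $V$ be high and $\ell=\lfloor n/4\rfloor$. We apply the standard IMS localization formula to the martingale index.

Put $\Theta=\frac\pi{2\ell}\sum_{k=\ell+1}^{2\ell}G_k$. Then $\Theta=\sum_k\theta_kE_k$, where $\theta_k$ rises linearly from $0$ at $k=\ell$ to $\pi/2$ at $k=2\ell$. Let $\Theta'$ be its mirror image. It acts on the last $2\ell$ sites, so it commutes with $\Theta$.

Each layer commutes with every second $G_k$. Hence $E_iHE_k=0$ for $|i-k|\ge2$, and
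$$H-\sin\Theta\,H\sin\Theta-\cos\Theta\,H\cos\Theta=\sum_{|i-k|=1}\big(1-\cos(\theta_i-\theta_k)\big)E_iHE_k$$
has norm $O(\ell^{-2})$. The same holds for $\Theta'$.

For a unit vector $\psi$, put
$$\psi_1=\sin\Theta\,\psi,\qquad\psi_2=\sin\Theta'\cos\Theta\,\psi,\qquad\psi_3=\cos\Theta'\cos\Theta\,\psi .$$
Then $\sum_i\|\psi_i\|^2=1$ and
$$\langle\psi,H\psi\rangle\ge\sum_i\langle\psi_i,H\psi_i\rangle-O(n^{-2}).$$
Lemma 10 applies to $\psi_1$, and its mirror image applies to $\psi_2$.

The vector $\psi_3$ lies in the subspace annihilated by the Haar projections of both the first and the last $2\ell$ sites. Keep only the gates inside these two blocks, which can only decrease $H$. On this subspace, the resulting two-layer operator is the product of the two block operators. By Theorem 1(b), its norm is at most $\lambda_0^2$, where $\lambda_0=\rho$ for $q\ge3$ and $\lambda_0=7/8$ for $q=2$. So
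$$\langle\psi_3,H\psi_3\rangle\ge(1-\lambda_0^2)\|\psi_3\|^2.$$
In all cases $\lambda_0^2<\rho$; for qubits this reads $49/64<4/5$.

Altogether $\lambda(V)\le\rho-\delta'+O(n^{-2})$ for some $\delta'>0$, uniformly over high $V$. For large $n$ this is less than $\rho\cos(\pi/n)$. Every other irrep either has $\lambda=0$ or occurs in $V_2$. By (5), the formula holds for large $n$. Take $n_0$ to be the largest of the thresholds for $q=2,3,4$. ∎

## 8. Two consequences

**Random-edge circuits.** We have $\sum_j(1-P_j)\ge H$. The vector used for (5) is an eigenvector of both operators, with the same eigenvalue. So, under the hypothesis of Theorem 1(a), the walk that applies a Haar gate to a uniformly random edge has gap exactly
$$\frac{1-\rho\cos(\pi/n)}{n-1}\qquad\text{for all }t\ge2 .$$

**Designs.** The moment operator of $L\ge2$ layers is within $\lambda(n,q)^{L-1}$ of the Haar moment operator. By [3, Lemma 4], a distance of at most $\epsilon q^{-2nt}$ gives a $t$-design with relative error $\epsilon$. Hence, for every $t$,
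$$L\ge1+\frac{2nt\log q+\log(1/\epsilon)}{\log\big((q^2+1)/(2q)\big)}$$
layers suffice when $q\ge3$ or $n\ge n_0$. For the remaining qubit chains, replace the denominator by $\log(8/7)$.
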